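# Scalar curvature stability of the three-sphere and the three-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three stability theorems in dimension three whose only curvature hypothesis is a lower bound on scalar curvature. They concern almost maximal extinction time, the Marques–Neves sphere theorem, and the Geroch torus theorem. In each case a region of the manifold is $C^0$-close to the model space minus a union of balls. These balls have small content in every dimension above one, with a bound linear in the deficit. We also disprove the intrinsic flat form of the Marques–Neves stability conjecture.

## 1. Introduction

Ambient manifolds are closed, oriented and three-dimensional. We write $|\cdot|$ for volume or area, and $\operatorname{minA}(g)$ for the infimal area of a closed embedded minimal surface.

### Previous results

If $R\ge6$, Ricci flow becomes extinct by time $1/4$. Bamler and Maximo [BM] proved that almost equality forces $C^0$-closeness to a round metric. Their theorem holds in all dimensions. In dimension three it assumes positive sectional curvature and a fixed topology. Under the same curvature assumption they deduced stability of the width theorem of Marques and Neves [MN].

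Marques and Neves conjectured that three-spheres with $R\ge6-o(1)$, $\operatorname{minA}\ge4\pi-o(1)$, and bounded volume and diameter converge to the unit sphere in the intrinsic flat sense [So, Conjecture 9.1]. Stufflebeam and Sweeney [SS] proved this in rotational symmetry.

Gromov [Gr] and Sormani [So, Conjecture 7.1] asked for stability of tori with $R\ge-o(1)$. Sormani's formulation assumes bounds on volume, diameter and $\operatorname{minA}$. Kazaras and Xu [KX1] disproved its intrinsic flat conclusion. The known positive results need a special form of the metric, an isoperimetric bound [BC], or Ricci curvature bounds [ABK, BX].

Stability after removing a small set is known for the positive mass theorem (Dong–Song [DS]) and for hyperbolic volume (Mondal–Yau [MY]). The latter proof uses Perelman's $\lambda$-functional and worldlines of the Ricci flow, as we do, but does not bound the boundary area of the removed set. For the positive mass theorem, Kazaras and Xu [KX2] ask whether the removed set coarsely has codimension at least two.

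### New results

Fix $q\in[1,2)$. All constants may depend on $q$.

**Definition.** $(M,g)$ is *$\mu$-near* $(N,h)$ if for every $\eta\in(0,1]$ there are finitely many open balls $B_j\subset N$, of radii $r_j\le1$, and a smooth embedding $\Phi:N\setminus\bigcup B_j\to M$ such that
$$\sum_j r_j^{-q}|B_j|\le\mu\eta^{-2}|N|,\qquad e^{-\eta}h\le\Phi^*g\le e^{\eta}h .$$

For a fixed model this says $\sum r_j^{3-q}\le C\mu\eta^{-2}$. In particular, the volume of $\bigcup B_j$ and the boundary area of the image of $\Phi$ are $O(\mu\eta^{-2})$. We claim nothing about the rest of $M$, which may contain spikes and bubbles.

Let $T(g)$ be the supremum of the times $t$ for which there are arbitrarily precise Ricci flows with surgery from $g$ that are nonempty at time $t$. It is at least the first singular time.

**Theorem A.** There are $\varepsilon_0,C>0$, independent of $M$, such that if $R_g\ge6$ and $T(g)\ge\frac14-\varepsilon$ with $0<\varepsilon\le\varepsilon_0$, then $(M,g)$ is $C\varepsilon$-near a space form of curvature one that is a connected summand of $M$.

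**Theorem B.** Every metric on $S^3$ satisfies the sharp inequality
$$\operatorname{minA}(g)\le16\pi\,T(g).$$
Consequently, if $R_g\ge6$ and $\operatorname{minA}(g)\ge4\pi-\varepsilon$ with $0<\varepsilon\le\varepsilon_0$, then $(S^3,g)$ is $C\varepsilon$-near the unit sphere.

On $T^3$, let $\operatorname{sys}(g)$ be the least area of a surface that is nonzero in $H_2(T^3;\mathbb Z)$. Note that $\operatorname{sys}\ge\operatorname{minA}$.

**Theorem C.** Given $A,V>0$ there are $\varepsilon_0,C>0$ with the following property. If $(T^3,g)$ has volume at most $V$, $\operatorname{sys}(g)\ge A$, and $R_g\ge-\varepsilon$ with $0<\varepsilon\le\varepsilon_0$, then it is $C\varepsilon$-near a flat torus with volume at most $3V$ and $\operatorname{sys}\ge A/2$.

**Theorem D.** The intrinsic flat conjecture of Marques and Neves is false. Moreover, Theorems A and B fail for $q=2$.

Thus both conjectures hold after excision, under weaker hypotheses than were proposed. Section 3 transfers information from a positive time back to time zero. Sections 4–6 supply that information, and Section 7 proves Theorem D.

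## 2. Facts about Ricci flow

We use Perelman's Ricci flow with surgery [P, KL], discarding only regions of large curvature. Fix an initial metric and a finite time interval. For sufficiently small precision parameter $\delta$, the following hold.

**(S1)** Surgery times are discrete. A surgery cuts a $\delta$-neck of radius $\zeta$. It attaches a cap which, after scaling, is $\delta$-close to a fixed rotationally symmetric model with $R\ge c>0$. It lowers volume by at least $\zeta^3$ and does not lower $\min R$. As $\delta\to0$, we have $\zeta\to0$, and $R\to\infty$ uniformly on the discarded regions.

**(S2)** $|\mathrm{Rm}|$ is bounded where $R$ is bounded above. Given $\epsilon_1>0$, there is $\Lambda$, independent of $\delta$, with the following property. Each point with $R\ge\Lambda$ satisfies $|\nabla R|\le CR^{3/2}$. It is the center of an $\epsilon_1$-neck, or lies in the core of a cap ending in such a neck, or lies in a closed component. On the cap or component, $R$ varies by a bounded factor.

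**(S3)** For every $\kappa>0$ there are $c,C>0$, *depending only on $\kappa$*, with the following property. Fix $t_->0$ and take $\delta$ small enough. Suppose $t\ge t_-$ and, in the universal cover of the time-$t$ slice, $|B(\tilde x,r)|\ge\kappa r^3$ for all $r\le\sqrt t$. Then $B(x,t,c\sqrt t)$ survives backward to time $(1-c)t$, with $|\mathrm{Rm}|\le C/t$ throughout.

Statement (S3) is Bamler's form of [P, 6.8 and 7.3]: see "bounded curvature around good points" in [Ba, §4]. It is stated there for large times and normalized initial data. Scaling up the initial metric gives the version above.

Let $\rho'=\frac23\rho^2$, and put $S=R-\rho$ and $E=\mathrm{Ric}-\frac\rho3g$. Then
$$(\partial_t-\Delta)S=2|E|^2+\tfrac43\rho S,\qquad \partial_tE=\Delta_LE+\tfrac23\rho E, \tag{2.1}$$
where $\Delta_L$ is the Lichnerowicz Laplacian. The condition $S\ge0$ is preserved. Along a worldline, the metric $\hat g(t)=\exp(\frac23\int_0^t\rho)\,g(t)$ changes by a factor of at most $\exp(2\int|E|\,dt)$.

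## 3. Going back to time zero

**Proposition 3.1.** Suppose $S\ge0$ and $|\rho|\le C_0$ on $[0,t_*]$, where $C_0^{-1}\le t_*\le C_0$. Let $N$ be a component at time $t_*$ with
$$\operatorname{diam}N\le C_0,\quad|\mathrm{Rm}|\le C_0,\quad\operatorname{inj}\tilde N\ge C_0^{-1},\quad\min_NS\le\varepsilon\le1 .$$
If the flow is sufficiently precise, then $(M,g(0))$ is $C\varepsilon$-near $(N,h)$. Here $h=\hat g(t_0)$ for some $t_0\le t_*$, the metric $h$ is uniformly equivalent to $g(t_*)$, and
$$|\nabla^j(\mathrm{Ric}_h-\tfrac{\rho(0)}3h)|\le C_j\sqrt\varepsilon\quad\text{for all }j.$$
The constants depend only on $C_0$, $q$ and $j$.

*Proof.* We use two local estimates.

First, let $Y\subset Y'$ be sets of worldlines surviving on $[t',t]$. Suppose that $Y'$ always contains the closed $\ell$-neighborhood of $Y$, and that $|\mathrm{Ric}|+|\rho|\le C\ell^{-2}$ on $Y'$. Then
$$\int_YS\,dv_{t'}+\int_{t'}^t\!\int_Y|E|^2\le e^{C(t-t')/\ell^2}\int_{Y'}S\,dv_t. \tag{3.1}$$
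To see this, take a nonincreasing $\beta$ that is positive on $[0,1)$, equals $1$ near $0$, and equals $(1-s)_+^2$ for $s\ge\frac12$. It satisfies $\beta''+C\beta'\ge-C'\beta$. By Laplacian comparison, $\chi=\beta(d_t(\cdot,Y)/\ell)$ satisfies $(\partial_t+\Delta)\chi\ge-C\ell^{-2}\chi$ weakly. Then (2.1) gives
$$\frac d{dt}\int\chi S\ge2\int\chi|E|^2-C\ell^{-2}\int\chi S,$$
which implies (3.1).

Second, where $|\mathrm{Rm}|\le Cr^{-2}$, we have $(\partial_t-\Delta)|E|\le Cr^{-2}|E|$. The mean value inequality therefore bounds $|E|^2$ by a constant times its average over a backward parabolic neighborhood of size comparable to $r$. This needs no injectivity radius bound.

*Starting the iteration.* By (S3), the flow has bounded curvature on $N\times[(1-c)t_*,t_*]$. The weak Harnack inequality gives $\int_NS\le C\varepsilon|N|$ at time $(1-\frac c4)t_*$. Put $t_0=(1-\frac c2)t_*$. The two local estimates and interior regularity give, at time $t_0$,
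$$\int_NS\le C\varepsilon|N|,\qquad|\nabla^jE|\le C_j\sqrt\varepsilon .$$
Set $h=\hat g(t_0)$. We may assume $\eta\ge\sqrt\varepsilon$, since otherwise we may cover all of $N$ by unit balls.

Let $a=(2-q)/8$. Choose $\gamma=c\eta$ so that $2\int_0^{t_0}\gamma t^{a-1}dt\le\eta/2$. Put
$$t_k=\theta^kt_0,\qquad\ell_k=Lt_k^{(1-a)/2},$$
where $\theta<1$ is close to $1$ and $L$ is large, both uniformly. Write $Z[r]$ for the $r$-neighborhood of $Z$ in $(N,h)$.

We construct sets $Z_k\subset N$, with $Z_0=\emptyset$, such that:

1. points outside $Z_k$ survive to time $t_k$ and satisfy $|E|\le\gamma t^{a-1}$ on $[t_k,t_0)$;
2. $m_k:=\int_{N\setminus Z_k}S\,dv_{t_k}\le C\varepsilon|N|$.

*The inductive step.* Outside $Z_k$, the metrics $g(t_k)$ and $h$ are uniformly equivalent. There is a continuous map from the time-$t_k$ ancestor of $N$ to $N$ that is the identity on surviving points. Indeed, at each surgery the cutting spheres become null-homotopic, so the identity extends over the removed pieces.

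Lifting this map to universal covers shows that points outside $Z_k[\ell_k]$ satisfy the volume hypothesis of (S3), with uniform $\kappa$. For our choice of $\theta$, they therefore survive to $t_{k+2}$ with $|\mathrm{Rm}|\le C/t_k$. By (3.1) with $\ell=\sqrt{t_k}$,
$$\int_{t_{k+2}}^{t_k}\int_{N\setminus Z_k[2\ell_k]}|E|^2\le Cm_k. \tag{3.2}$$

Let $F_k$ consist of the points $x\notin Z_k[3\ell_k]$ with $|E|(x,t)>\gamma t_k^{a-1}$ for some $t\in[t_{k+1},t_k]$. Set
$$Z_{k+1}=(Z_k\cup F_k)[4\ell_k].$$
Then property 1 holds. Outside $(Z_k\cup F_k)[3\ell_k]$ we have $|\mathrm{Ric}|\le Ct_k^{a-1}$ on $[t_{k+1},t_k]$. So we may apply (3.1) again, at the larger scale $\ell=t_k^{(1-a)/2}$. This gives $m_{k+1}\le e^{Ct_k^a}m_k$. Since $\sum t_k^a<\infty$, property 2 holds uniformly.

*Counting the balls.* Let $\{x_i\}$ be a maximal $2\sqrt{t_k}$-separated subset of $F_k$. By the mean value inequality, each ball $B(x_i,\sqrt{t_k})$ contributes at least $c\gamma^2t_k^{2a-1}|B(x_i,\sqrt{t_k})|$ to (3.2). With $r=C\ell_k$, Bishop–Gromov gives
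$$\sum_ir^{-q}|B(x_i,r)|\le C\varepsilon\eta^{-2}\,t_k^{1-q/2-7a/2}\,|N|.$$
The exponent equals $a/2$, so these bounds are summable in $k$. The balls cover every $Z_k$, because $Z_k\subset\bigcup_{j<k}F_j[C\ell_j]$. Balls of radius greater than one can be replaced by boundedly many unit balls.

Stop once the flow is smooth on $[0,t_k]$ and $\hat g$ changes there by a factor of at most $e^{\sqrt\varepsilon/2}$. This determines $t_-$ in (S3) in terms of $g(0)$ and $\varepsilon$. The worldlines define $\Phi$. ∎

**Lemma 3.2.** Suppose that either $|\nabla^j(\mathrm{Ric}_h-2h)|\le C_j\tau$ for all $j$, or that $N=T^3$ has bounded diameter and $|\nabla^j\mathrm{Ric}_h|\le C_j\tau$ for all $j$. For small $\tau$, the metric $h$ is $C\tau$-close in $C^0$ to a metric of curvature $1$ or $0$, respectively.

*Proof.* In the first case run normalized Ricci flow on the universal cover, which has bounded geometry by Klingenberg's theorem. Hamilton's pinching estimate [H] bounds the traceless Ricci tensor by $C\tau e^{-ct}$. Interior estimates and the Bianchi identity give the same bound for the oscillation of $R$. So the metric moves by at most $C\tau$, equivariantly, to its round limit.

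In the second case take harmonic one-forms $\alpha_1,\alpha_2,\alpha_3$ that are orthonormal for the averaged $L^2$ product. Bochner's formula and elliptic estimates give $|\alpha_i|\le C$ and $|\nabla\alpha_i|^2\le C\tau$. Hence $|\Delta\langle\alpha_i,\alpha_j\rangle|\le C\tau$, and $\langle\alpha_i,\alpha_j\rangle=\delta_{ij}+O(\tau)$. The metric $\sum\alpha_i^2$ is flat. ∎

Being $C\varepsilon$-near is trivial for $\eta\le C\sqrt\varepsilon$. It is therefore preserved, with a larger constant, when $h$ is replaced using Lemma 3.2 with $\tau=\sqrt\varepsilon$.

## 4. Proof of Theorem A

Take $\rho=6/(1-4t)$ and a very precise flow with a component at time $\frac14-2\varepsilon$. Let $N_t$ be its ancestors. Let $\lambda(t)\ge\rho(t)$ be the lowest eigenvalue of $-4\Delta+R$ on $N_t$, with normalized eigenfunction $u=e^{-f/2}$. Put
$$d\nu=e^{-f}dv,\qquad G=\mathrm{Ric}+\nabla^2f-\tfrac\lambda3g.$$
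Between surgeries, Perelman's formula reads
$$\lambda'=\tfrac23\lambda^2+2\int|G|^2d\nu. \tag{4.1}$$

**Step 1: surgeries are negligible** (compare [P, §8]). Let $T'$ be the first time at which $\min_{N_t}R\ge1/\varepsilon$, or $\frac14-2\varepsilon$ if there is none. The maximum principle gives $T'\ge\frac14-4\varepsilon$. Before $T'$, (S2) provides a ball of definite radius with bounded curvature. So $\lambda$ is bounded independently of $\delta$, and we may take $\Lambda\ge2\lambda$ in (S2).

On a post-surgery slice, let $d$ be the distance from $\{R\le\Lambda\}$ in the metric $Rg$. A minimizing geodesic with endpoints outside a cap cannot visit its core, since it would cross the neck twice. On necks, $|\nabla\log R|\le C\epsilon_1\sqrt R$. For small $\epsilon_1$ it follows that $d\ge6\log R-C$.

Apply the identity
$$\int4|\nabla(\phi u)|^2=\int\big(4|\nabla\phi|^2+(\lambda-R)\phi^2\big)u^2$$
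with $\phi=e^{d/4}$. It gives $\int_{R>\Lambda}R\phi^2u^2\le4\lambda$. So $u^2$ has mass at most $C\zeta^6$ near a cap of radius $\zeta$.

Cutting $u$ off there gives a test function on the pre-surgery slice. Thus $\lambda$ drops by at most $C\zeta^4$ per cap. These constants depend on $g$ and $\varepsilon$, but not on $\delta$. Since $\sum\zeta^3$ is bounded, the total drop is less than $\varepsilon$ for small $\delta$.

**Step 2: a good time.** Integrating (4.1) gives
$$\tfrac23(\tfrac14-t)\ge\frac1{\lambda(t)}\ge\tfrac23(T'-t)-\varepsilon+\int_t^{T'}\frac2{\lambda^2}\int|G|^2d\nu .$$
So at some regular time $t_1\in(0,\frac18)$ we have, with universal $C$,
$$\int(|\nabla f|^2+S)\,d\nu=\lambda-\rho\le C\varepsilon,\qquad\int|G|^2d\nu\le C\varepsilon.$$
The eigenvalue equation says $\operatorname{tr}G=|\nabla f|^2-\Delta f$. The weighted Bochner formula and an integration by parts give
$$\int|\nabla^2f|^2d\nu\le\int(3|G|^2+|G||\nabla f|^2)\,d\nu,\qquad\int|\nabla f|^4d\nu\le4\int|\nabla f|^2|\nabla^2f|\,d\nu .$$
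Therefore, on $N=N_{t_1}$,
$$\int\big(|E|^2+S+|\nabla^2f|^2+|\nabla f|^2+|\nabla f|^4\big)d\nu\le C\varepsilon. \tag{4.2}$$

**Step 3: weighted comparison.** We claim that
$$\operatorname{diam}N\le10,\qquad\nu(B(y,r))\ge cr^{7/2}\quad(y\in N,\ r\le10). \tag{4.3}$$
We adapt arguments of Petersen–Wei [PW] and Aubry [Au] to the effective dimension $7/2$.

Put $k=|E|+|\nabla^2f|+2|\nabla f|^2$, so that $\int k^2d\nu\le C\varepsilon$. Along a minimizing ray let $\Theta(r)$ be the polar density of $\nu$, and let $m=\Theta'/\Theta$. Since $\mathrm{Ric}+\nabla^2f-2\,df^2\ge(2-k)g$, the Riccati inequality gives $m'+\frac25m^2\le k-2$.

We compare $m$ with one of two functions $m_0$. The first is $5/(2r)$. The second equals $\sqrt5\cot(2r/\sqrt5)$ until it reaches a chosen value $-K$, which happens before $r=3.6$, and is constant afterward. Both satisfy $m_0'+\frac25m_0^2\ge-2$. The function $\psi=(m-m_0)_+$ vanishes near $0$ and satisfies
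$$(\psi^3\Theta)'\le\big(3k\psi^2-\tfrac15\psi^4-\tfrac75m_0\psi^3\big)\Theta .$$
By the inequalities of Young and Gronwall, on initial segments of length at most $30$,
$$\int\psi^4\Theta\le C_K\int k^2\Theta. \tag{4.4}$$

With the first choice of $m_0$, the function $v(r)=\nu(B(y,r))$ satisfies $rv'\le\frac72v+r\int_{B(y,r)}\psi\,d\nu$. Use Hölder's inequality, (4.4), and the integrability of $r^{-7/8}$. For $r\le r'\le10$ this gives
$$\big(r^{-7/2}v(r)\big)^{1/4}\ge\big(r'^{-7/2}v(r')\big)^{1/4}-C\Big(\int_{B(y,r')}k^2d\nu\Big)^{1/4}. \tag{4.5}$$

Among the Voronoi cells of a maximal $30$-separated set, some cell $W$ has $\int_Wk^2d\nu\le C\varepsilon\,\nu(W)$. It is star-shaped about its center $x$ and contains $B(x,15)$. With the second choice of $m_0$, we have $\Theta'\le(\psi-K)\Theta$ for $r\ge3.6$. Integrating against a cutoff that rises from $0$ to $1$ on $[3.6,4]$ gives
$$\nu(W\setminus B(x,4))\le(C/K+C_K\varepsilon^{1/4})\,\nu(W).$$

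Suppose $d(x,y)=5$. Then $B(x,4)\subset B(y,9)\subset W$, so (4.5) gives $\nu(B(y,1))\ge c\,\nu(W)$. This is a contradiction for large $K$ and small $\varepsilon$. Hence $N\subset B(x,5)$, and (4.5) now proves (4.3).

**Step 4: smoothing.** Keep $f$ fixed in time, and put
$$s=t-t_1,\qquad d\nu_t=e^{-f}dv_t,\qquad J(t)=\int_N(|E|^2+S)\,d\nu_t.$$
Consider times $t\le\frac16$ up to which $N$ evolves smoothly with $|E|\le s^{-7/8}$. This bound is integrable, so the metrics are uniformly equivalent. Thus (4.3), and the bounds on $\nabla f$ in (4.2), persist up to constants.

In dimension three, $|\mathrm{Rm}|\le C(1+|E|)$. By (2.1),
$$J'\le\int\Big(C(1+|E|)|\nabla E||\nabla f|-2|\nabla E|^2\Big)d\nu_t+C(1+\sup|E|)J\le C(1+\sup|E|)(J+\varepsilon).$$
Hence $J\le C\varepsilon$.

Let $Q=\max s^{7/8}|E|$ over these times. Interior estimates give $|\nabla E|\le CQs^{-11/8}$. So $|E|\ge\frac12Qs^{-7/8}$ on a ball of radius $c\sqrt s$ about the maximum point. By (4.3), $J\ge cQ^2$ at that time. Thus $Q\le C\sqrt\varepsilon$, which improves the assumed bound.

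No surgery can intervene. A neck of radius $\zeta$ would force $J\ge c\zeta^{-1/2}$, and $R$ is not large everywhere on $N$. So $N$ evolves smoothly until $t_*=\frac16$, where $|E|\le C\sqrt\varepsilon$ and $\min S\le C\varepsilon$. Klingenberg's theorem bounds $\operatorname{inj}\tilde N$ from below. Proposition 3.1 and Lemma 3.2 finish the proof. ∎

## 5. Proof of Theorem B

The usual width is unsuitable here. Min-max surfaces can be disconnected, and the width is unbounded on spheres with $R\ge6$ [Mo]. We introduce a substitute, analogous to the tangles of Robertson and Seymour in graph theory.

Sets of finite perimeter form a $\mathbb Z_2$-vector space under symmetric difference, written $+$. Give it the $L^1$ topology. The perimeter $P$ is subadditive, and $\{P\le b\}$ is compact.

**Definition.** A *$b$-character* is a continuous map $\sigma:\{P\le b\}\to\mathbb Z_2$ with $\sigma(M)=1$ and
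$$\sigma(\Omega+\Omega')=\sigma(\Omega)+\sigma(\Omega')\quad\text{whenever }P(\Omega)+P(\Omega')\le b .$$
The *additive width* $w(g)$ is the supremum of the $b$ for which a $b$-character exists.

On a connected manifold, having more than half the volume defines a character for small $b$. A path from $\emptyset$ to $M$ shows that $w<\infty$. The function $w$ is locally Lipschitz in $g$. On a disjoint union it is the maximum over the components.

On $S^3$, a *configuration* is either a connected closed embedded minimal surface of index at most one, or a pair of intersecting connected stable ones. The area of a pair is the sum of the two areas.

**Proposition 5.1.** If all closed embedded minimal surfaces in $(S^3,g)$ are nondegenerate, then $w(g)$ is the area of a configuration.

### 5.1 Tools

Let $\mathcal A(g)$ be the set of finite sums of areas of connected closed embedded minimal surfaces of index at most one. We use the following facts.

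- **Interpolation** [Pi, 3.8], [MN2, §§13–14], [ZZ]. Given $b,\delta>0$, any two sufficiently close sets in $\{P\le b\}$ are joined by a path in $\{P\le b+\delta\}$ whose boundaries also vary continuously as varifolds.
- **Min-max** [Z, Theorem 4.1]. Suppose the infimum of $\sup P$ over paths between two sets exceeds both their perimeters. For bumpy $g$, it is the area of a closed embedded minimal surface of index at most one, possibly disconnected, with multiplicity one. For any $g$ it lies in $\mathcal A(g)$, by [Sh].
- **Finiteness** [Sh]. Under the hypothesis of Proposition 5.1, there are finitely many minimal surfaces of index at most one and bounded area. For nearby metrics, all such surfaces are continuations of these.
- **Local minimality** [W1, MR]. A set with strictly stable boundary is an $L^1$-local minimizer of $P$.

Given $\Omega$, minimize $P$ among the sets joined to it by a $\delta$-chain in $\{P\le P(\Omega)\}$. The result $\Omega^*$ is a local minimizer. It has smooth stable boundary, so $P(\Omega^*)\in\mathcal A$. For small $\delta$, it is joined to $\Omega$ by a path on which $P$ exceeds $P(\Omega)$ arbitrarily little. We call $\Omega^*$ a *descent* of $\Omega$.

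**Lemma 5.2.** If $0<a<b<b'$ and $\mathcal A\cap[a,b']=\emptyset$, then every $a$-character extends uniquely to a $b$-character.

*Proof.* A descent of a set in $\{P\le b\}$ has perimeter less than $a$. We are forced to put $\sigma(\Omega)=\sigma(\Omega^*)$. By min-max, two sets in $\{P<a\}$ that are joined in $\{P\le b'\}$ are joined in $\{P<a\}$. So $\sigma$ is well defined, and it is continuous by interpolation.

If $P(\Omega_1)+P(\Omega_2)\le b$, then $P(\Omega_1^*)+P(\Omega_2^*)$ lies in $\mathcal A$ and so is less than $a$. The sum of the two paths joins $\Omega_1+\Omega_2$ to $\Omega_1^*+\Omega_2^*$ in $\{P<b'\}$. This proves additivity. ∎

### 5.2 Proof of Proposition 5.1

By finiteness and approximation, we may assume that $g$ is bumpy. We may also assume that the connected minimal surfaces of index at most one and area at most $w+1$ have rationally independent areas. Suppose that no configuration has area $w$.

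Choose $0<a<w$ with $\mathcal A\cap[a,w)=\emptyset$. By Lemma 5.2, an $a$-character extends to a function $\sigma$ on $\{P<w\}$. We will extend $\sigma$ to a $w$-character. By compactness, any $w$-character extends to a $(w+\delta)$-character, so this contradicts the definition of $w$.

**Step 1: $\sigma$ is uniformly continuous on $\{P<w\}$.** Otherwise there are two sequences with the same limit and different values of $\sigma$. The min-max values between their descents are at least $w$ and tend to $w$. Since $\mathcal A$ is discrete, $w=|\Gamma|$ for a min-max surface $\Gamma$. By assumption $\Gamma$ is disconnected. Write $\Gamma=\Gamma_1\sqcup\Gamma_2$, with $\Gamma_1$ connected.

For a nearby metric in which $\Gamma$ is still minimal, its area is the only point of $\mathcal A$ in $[a,w+c]$. This follows from rational independence. We use this observation twice.

First let $g'=e^{-2\phi}g$, where $\phi$ is small, positive off $\Gamma$, and vanishes to infinite order on $\Gamma$. Write $P'$ for its perimeter. By Lemma 5.2, $\sigma$ extends to a function $\sigma'$ on $\{P'<w\}$ that is a $b$-character of $g'$ for every $b<w$.

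Next fix a small $r$. Let $K_1$ be the closed $2r$-tube about $\Gamma_1$, and let $K_2$ be the complement of the open $r$-tube. We claim:

$(*)$ $\sigma'$ is uniformly continuous on $\{\Omega:P'(\Omega)<w,\ \partial\Omega\subset K_j\}$ for $j=1,2$.

Take $g_j=e^{-2\phi_j}g'$, where $0\le\phi_j\le s$ is small, equals $s$ near $K_j$, and vanishes near $\Gamma_{3-j}$. The family in $(*)$ lies in $\{P_j<e^{-2s}w\}\subset\{P'<w\}$. There $\sigma'$ is a $b$-character of $g_j$ for every $b<e^{-2s}w$. Since $|\Gamma|_{g_j}>e^{-2s}w$, Lemma 5.2 extends it continuously to the compact set $\{P_j\le e^{-2s}w\}$. This proves $(*)$.

Now let $\Omega_i\to\Omega$ with $P(\Omega_i)<w$. We show that every subsequential limit of $\sigma(\Omega_i)$ is determined by $\Omega$. If $\limsup P'(\Omega_i)<w$, the limit is $\sigma'(\Omega)$.

Otherwise we may assume $P'(\Omega_i)\to w$. The perimeter then concentrates on $\Gamma$, so $\partial\Omega$ is a union of components of $\Gamma$. Let $m_i\to0$ be the perimeter of $\Omega_i$ in $K_1\cap K_2$. By coarea, some tube of radius in $(r,2r)$ has boundary meeting $\partial\Omega_i$ in length at most $m_i/r$. By the isoperimetric inequality, $\Omega_i$ is full or empty on each of its two boundary components, up to area $Cm_i^2$.

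Let $H_i$ agree with $\Omega_i$ in this tube, and be correspondingly full or empty on each side. Then $\partial H_i\subset K_1$ and $\partial(\Omega_i+H_i)\subset K_2$. For large $i$,
$$P'(H_i)+P'(\Omega_i+H_i)\le P(\Omega_i)-cm_i+Cm_i^2<w .$$
By additivity and $(*)$,
$$\sigma(\Omega_i)\to\sigma'(H)+\sigma'(\Omega+H),\qquad\text{where }\partial H=\partial\Omega\cap\Gamma_1.$$
This value depends only on $\Omega$, and it equals $\sigma'(\Omega)$ if $P'(\Omega)<w$. This contradiction completes Step 1.

**Step 2: the extension.** Extend $\sigma$ continuously to the closure of $\{P<w\}$. The remaining sets in $\{P\le w\}$ are local minimizers of perimeter $w$. There are finitely many, and their boundaries are disconnected by assumption. Write each as a sum of sets bounded by its boundary components, and define $\sigma$ additively.

It remains to check additivity when $P(\Omega)+P(\Omega')=w$ and both terms are positive. If one of the sets is not a local minimizer, approximate it by sets of smaller perimeter and pass to the limit. Otherwise $\Omega+\Omega'=H_1+\dots+H_n$, where each $\partial H_j$ is connected and stable, and
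$$\sum P(H_j)=w,\qquad\sum\sigma(H_j)=\sigma(\Omega)+\sigma(\Omega').$$

If the boundaries are disjoint, then $\Omega+\Omega'$ is a local minimizer and additivity holds by definition. So suppose that $\partial H_1$ meets $\partial H_2$. Then $n\ge3$, since no configuration has area $w$. Hence $\sigma(H_1+H_2)=\sigma(H_1)+\sigma(H_2)$.

The two surfaces either coincide or cross. In both cases $H_1+H_2$ is a limit of sets $H$ with $P(H)<P(H_1)+P(H_2)$. Additivity applies to $H+H_3+\dots+H_n$, and we pass to the limit. ∎

### 5.3 The additive width along the flow

For a connected two-sided minimal surface $\Sigma$ with normal $n$, put $Q=\int_\Sigma(\mathrm{Ric}(n,n)+|\mathrm{II}|^2)$. The Gauss equation gives
$$\frac d{dt}|\Sigma|=-4\pi\chi(\Sigma)-Q\ \text{ under Ricci flow},\qquad\int_\Sigma R\le4\pi\chi(\Sigma)+2Q. \tag{5.1}$$
If $\Sigma$ is stable, then $Q\le0$. If it has index one and genus $k$, then $Q\le8\pi\lfloor(k+3)/2\rfloor$ by Hersch's trick [MN]. So every configuration $\Gamma$ satisfies
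$$\frac d{dt}|\Gamma|\ge-16\pi,\qquad\int_\Gamma R\le32\pi .$$
By approximation and [Sh], every metric on $S^3$ satisfies $\operatorname{minA}\le w$. If $R>0$, it also satisfies $w\le32\pi/\min R$.

A two-sided stable surface in $\{R\ge\Lambda\}$ has intrinsic inradius at most $C/\sqrt\Lambda$ [SY]. On a surface of index at most one, one of any two disjoint domains is stable. Hence, for a universal $C$:

**(N)** If $R\ge\Lambda>0$ on $B(x,C/\sqrt\Lambda)$, then every connected closed two-sided minimal surface of index at most one through $x$ lies in this ball. So does every configuration through $x$, which then has area at most $32\pi/\Lambda$.

A smooth path of metrics can be perturbed arbitrarily little so that the hypothesis of Proposition 5.1 holds at almost every time [MNS, proof of Lemma 2]. The nondegenerate surfaces lie on countably many smooth branches. So the Lipschitz function $w$ has, almost everywhere, the same derivative as the area of a configuration realizing it. Letting the perturbation tend to zero gives two conclusions.

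(a) Along a smooth Ricci flow, $w+16\pi t$ is nondecreasing.

(b) Suppose a path of metrics changes only in a region whose $C/\sqrt\Lambda$-neighborhood always has $R>\Lambda$. Then $\max(w,32\pi/\Lambda)$ is constant along it.

Now consider a slice just before a surgery. Scale a surgery neck to radius one, and deform its central part to an exact cylinder. Write the model cap as $\varphi(s)^4(ds^2+g_{S^2})$, where $\varphi=1$ for $s\le0$ and $\varphi$ decays like $e^{-s/2}$. For such metrics, $R\ge c$ means
$$2\varphi-8\varphi''\ge c\varphi^5 .$$
This condition is convex in $\varphi$. It holds, with $c/16$, for $\varphi_L(s)=\varphi(s)+\varphi(2L-s)$.

Cut off the exponentially small term at each end of $\varphi_L$. Stretch a piece of the cylinder, interpolate linearly to $\varphi_L$ for a large $L$, and then increase $L$. This pinches the neck into two caps while keeping $R$ uniformly positive. By (b), $\max(w,C\zeta^2)$ is unchanged.

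As $L\to\infty$, the manifold splits into three pieces $N_1',N_0,N_2'$ with perimeters tending to zero. For $j=1,2$, the piece $N_j'$ is almost isometric to a capped manifold $N_j$ minus a tiny ball. The middle piece $N_0$ shrinks to $\emptyset$ through slabs of tiny perimeter.

So, for fixed $b$ and large $L$, a $b$-character has $\sigma(N_j')=1$ for some $j\in\{1,2\}$. Then $\Omega\mapsto\sigma(\Omega\cap N_j')$ is a $(b-o(1))$-character on $N_j$. Hence the original width is at most $\max(w(N_1),w(N_2),C\zeta^2)$.

Repeat this for all surgery necks. The discarded pieces have large scalar curvature, and so small $w$. On the retained pieces, (b) lets us deform the model caps linearly to the actual ones.

Thus $\max(w,\beta)$ does not jump down at surgeries, where $\beta\to0$ as $\delta\to0$. Together with (a), this shows that $\max(w,\beta)+16\pi t$ is nondecreasing until extinction. Therefore
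$$\operatorname{minA}(g)\le w(g)\le16\pi T(g).$$
The second assertion of Theorem B follows from Theorem A. ∎

## 6. Proof of Theorem C

Let $N$ be a Riemannian three-torus. Identify $\pi_1N=\mathbb Z^3$ and $H_2(N)=\Lambda^2\mathbb Z^3$. Let $\|\xi\|$ be the least mass of a real cycle in the class $\xi$. In codimension one, real and integral minimization agree [F]. So $\|\xi\|\ge\operatorname{sys}$ for every nonzero integral class.

The first lemma follows Guth's slicing method [Gu].

**Lemma 6.1.** Let $Z\subset\mathbb Z^3\setminus\{0\}$ be finite. There is a loop $X$ whose class is nonzero and parallel to no element of $Z$, such that $|B(\tilde p,r)|\ge r^3/3$ in $\tilde N$ for all $p\in X$ and $r>0$.

*Proof.* Choose $\alpha,\beta_1,\beta_2\in H^1(N;\mathbb Z)$ with nonzero product, such that $\alpha$ vanishes nowhere on $Z$. An area-minimizing cycle dual to $\alpha$ has a component $\Sigma$ with $\int_\Sigma\beta_1\wedge\beta_2\ne0$. A length-minimizing cycle in $\Sigma$ dual to $\beta_1$ has a component $X$ with $\beta_2(X)\ne0$. Since $\alpha(X)=0$, the class of $X$ is as required.

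Both cycles remain minimizing when lifted to $\tilde N$ and to the preimage of $\Sigma$, respectively. Indeed, a better competitor would descend to a finite cover and push forward to a better real cycle. The lifts bound integer-valued functions, whose superlevel sets minimize perimeter. The perimeter of such a set inside a ball is at most that of the ball.

Each lift of $X$ is noncompact. So intrinsic circles about $\tilde p$ have length at least $2r$, and intrinsic disks have area at least $r^2$. Hence $|\partial B(\tilde p,r)|\ge r^2$ for almost every $r$. ∎

Put $\Gamma_p(r)=\{z\in\mathbb Z^3:d(\tilde p,z\tilde p)\le r\}$.

**Lemma 6.2.** There are universal $K,C$ with the following property. Let $X$ be a loop whose class is nonzero and parallel to no nonzero element of $\bigcup_p\Gamma_p(K)$. Suppose $|N|\le1/C$. Suppose also that $|\mathrm{Rm}|\le K^{-3}$ and $\operatorname{inj}\tilde N\ge100K$ over the $200K$-neighborhood of $X$. Then $\operatorname{diam}N\le20K$ or $\operatorname{sys}\le C|N|$.

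*Proof.* We may assume $\operatorname{sys}>|N|$. Let $U$ be the closed $K$-neighborhood of $X$. For $p\in U$, the lifted ball $B(\tilde p,20K)$ is almost Euclidean, so we can fill cycles in it by coning. Counting preimages gives
$$\#\Gamma_p(2)\ge c/|B(p,1)|. \tag{6.1}$$

*Rank three.* Suppose some $\Gamma_p(K)$ with $p\in U$ contains three independent elements. Coning the faces and interior of a cube gives a map $T^3\to B(p,10K)\subset N$ of nonzero degree. It is onto, so $\operatorname{diam}N\le20K$.

*Rank two.* Suppose some $\Gamma_p(K)$ has rank two. Choose $z,z'$ in it such that $z\wedge z'$ is the largest possible multiple $m$ of a primitive class. Then $\Gamma_p(K)\subset[-1,1]z+[-1,1]z'$, which contains at most $9m$ lattice points. By (6.1), $m\ge c/|N|$. Filling the commutator gives $m\cdot\operatorname{sys}\le\|z\wedge z'\|\le CK^2$, as required.

*Rank one.* In the remaining case, the line spanned by $\Gamma_p(K)$ is locally constant on $U$. Let $z$ be its primitive generator. Let $k_p$ be the largest $k$ with $kz\in\Gamma_p(2)$, and let $c_p$ be a corresponding loop of length at most $2$. By (6.1), $1/k_p\le C|B(p,1)|$.

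Let $\gamma$ be a shortest loop in $U$ with class $y\notin\mathbb Zz$. It exists because $X$ competes, and its length exceeds $K$. Splitting $\gamma$ by a chord shows:

$(**)$ Any two points of $\gamma$ bound an arc of $\gamma$ no longer than their distance within $U$.

Mark points along $\gamma$ at spacings between $5$ and $10$. Move each by at most $1$ within $U$, to a point $p_j$ with $B(p_j,1)\subset U$. These balls are disjoint by $(**)$, so
$$\sum_j1/k_{p_j}\le C|N|. \tag{6.2}$$

**Claim.** There is $C_1$, independent of large $K$, with the following property. For consecutive points $p=p_j$ and $p'=p_{j+1}$, there are a sign and an infinite walk in $\Gamma_p(C_1)$ with steps $e=k_pz$ and $e'=\pm k_{p'}z$.

Assume the claim. The walk repeats, so $ak_p=a'k_{p'}$, where $a,a'>0$ count the steps in a closed portion. Cone the resulting polygon in $\tilde N$, project, and divide by $ak_p$. This gives a real chain near $p$ with boundary $c_p/k_p-c_{p'}/k_{p'}$ and mass at most $C(1/k_p+1/k_{p'})$.

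The sum of these chains is a cycle of mass at most $C|N|$, by (6.2). To find its class, lift the chains successively along $\gamma$ to $\tilde N/\mathbb Zz$. The lifted chain joins $c_{p_1}/k_{p_1}$ to its $y$-translate. This cover has $H_2=0$, so the chain is homologous to a homotopy cylinder divided by $k_{p_1}$. The class is therefore $\pm y\wedge z\ne0$, and $\operatorname{sys}\le C|N|$.

*Proof of the claim.* Suppose it fails along a sequence with $C_1,K\to\infty$. A subsequence of $(\tilde N,\tilde p,\mathbb Z^3)$ converges to $(\mathbb R^3,0,G)$, where $G$ is a closed abelian group of orientation-preserving isometries. Such a group acts cocompactly by translations on some invariant affine subspace $\Pi$.

By maximality of $k_p$, all higher powers of $e$ move $\tilde p$ by more than $2$. So the limit of $e$ has no fixed point, and it translates $\Pi$ nontrivially. The same holds for $e'$. Also $\dim\Pi\ne3$, since otherwise $N$ would have bounded diameter and $\Gamma_p(K)$ would have rank three.

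Suppose $\dim\Pi=2$. Then $G$ consists of translations, and $\mathbb R^3/G=Y\times\mathbb R$ with $Y$ compact of some diameter $d$. Fix $r=10(d+1)$. The disjoint balls $B(p_j,1)$ number at least $K/10$, so by Bishop–Gromov $\gamma$ leaves every bounded ball. It therefore has an arc along which the height changes by $6r$.

Within distance $r$ of a point of this arc at mid-height, there is a point $o$ with $B(o,r)\subset U$. By coarea, some sphere about $o$ with radius in $(\frac r2,\frac r2+1)$ has area at most $|N|$. Its upper part is a cycle of diameter at most $2d+2$, which the arc crosses algebraically once.

This cycle is null-homologous because $\operatorname{sys}>|N|$. So the rest of $\gamma$ also meets it. The two meeting points are within $2d+2$ of each other in $U$, but both arcs between them are longer than $r$. This contradicts $(**)$.

Thus $\Pi$ is a line. Choose the sign so that $e$ and $e'$ translate it in opposite directions. Steps have displacement at most $26$. Always stepping toward the origin along $\Pi$ keeps that coordinate in $[-30,30]$. Elements of $G$ with coordinate in $[-31,31]$ move $0$ by at most $31+2d(0,\Pi)$.

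Put $C_2=32+2d(0,\Pi)$. By convergence on the bounded set $\Gamma_p(C_2+26)$, the walk stays inductively in $\Gamma_p(C_2)$. This contradicts $C_1\to\infty$. ∎

*Proof of Theorem C.* Run a very precise flow, with $\rho(0)=-\varepsilon$. At each time exactly one component $N_t$ is a torus.

Its systole is realized by a connected stable surface of positive genus. By (5.1), the systole is nondecreasing between surgeries. By (N), this surface avoids the surgery caps, since otherwise it would lie in a ball. So the systole does not drop at surgeries, and $\operatorname{sys}(N_t)\ge A$.

Fix a time $L$, and take $\varepsilon$ so small that $|N_L|\le e^{\varepsilon L}V\le2V$. Consider a point of $N_L$ with the volume growth of Lemma 6.1. By (S3) and the Cheeger–Gromov–Taylor estimate, $|\mathrm{Rm}|\le C/L$ and $\operatorname{inj}\tilde N_L\ge c\sqrt L$ within distance $c\sqrt L$ of it.

Divide lengths by $D=c'\sqrt L$, with $c'$ small and universal. Lemma 6.1 then supplies a loop as in Lemma 6.2. The rescaled volume is at most $2V/D^3$, and the rescaled systole is at least $A/D^2$. For $L=L(A,V)$ large, the second alternative of Lemma 6.2 is impossible.

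So $N_L$ has bounded diameter and curvature, and its universal cover has injectivity radius bounded below. A torus has a point with $R\le0$, so $\min S\le\varepsilon$. Proposition 3.1 and Lemma 3.2 now apply. The resulting flat metric is $C\sqrt\varepsilon$-close to $g(t_0)$, which gives its volume and systole bounds. ∎

## 7. Proof of Theorem D

We use the drawstring ansatz of Kazaras and Xu [KX1]:
$$g=e^{-2u(r)}(dr^2+f(r)^2d\theta^2)+e^{2u(r)}d\tau^2,\qquad R=2e^{2u}(-f''/f-u'^2).$$
The tori $\{r=\text{const}\}$ have mean curvature $e^uf'/f$. Drawstrings are known to preserve some positive lower bound on $\operatorname{minA}$ [KX2]. The new point is the sharp bound $4\pi$.

The unit sphere corresponds to $e^{2u_0}=1-r^2$ and $f_0=r\sqrt{1-r^2}$. Let $\gamma$ be the great circle $\{r=0\}$. Choose logarithmic cutoffs $v_i$ with values in $[-1,0]$, equal to $-1$ near $0$, supported in $[0,1/i]$, and satisfying $\int rv_i'^2dr\to0$. Put $u_i=u_0+v_i$ and $Q_i=u_i'^2+3e^{-2u_i}$. Solve
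$$f_i''=-Q_if_i,\qquad f_i(0)=0,\quad f_i'(0)=1 .$$
This metric is smooth at the axis and has $R=6$.

Since $\int r|Q_i-Q_0|\,dr\to0$, Gronwall's inequality gives $f_i'\to f_0'$ uniformly on $[0,\frac12]$. Interpolate between $f_i$ and $f_0$ on $[\frac14,\frac12]$. We obtain metrics $g_i$ on $S^3$ with $R\ge6-o(1)$. They are uniformly bi-Lipschitz to the round metric and converge to it smoothly off $\gamma$. The tori with $r\le\frac12$ are strictly mean convex.

**The bound $\liminf\operatorname{minA}(g_i)\ge4\pi$.** Take closed minimal surfaces in $g_i$ of bounded area. By the maximum principle they meet $\{r\ge\frac12\}$. So a subsequence converges off $\gamma$ to a nonzero integral varifold $W$ that is stationary in $S^3\setminus\gamma$. By [W2], $W$ and its tangent cones are boundaries mod 2.

If the support of $W$ misses $\gamma$, monotonicity shows that its mass is at least $4\pi$. Otherwise let $x\in\gamma$ lie in the support. By Allard's reflection principle [Al, §3], the sum of $W$ and its rotation by $\pi$ about $\gamma$ is stationary. So the mass of $W$ is at least $4\pi$ times its density at $x$.

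The link of a tangent cone at $x$ is a nonzero integral geodesic net on $S^2$. It is stationary away from two poles, and has even degree at each pole. If it misses both poles, it is stationary and has length at least $2\pi$. If it has degree $k\ge2$ at a pole, reflection and monotonicity give length at least $k\pi\ge2\pi$. So the density is at least one, and the bound follows.

**The limit is not round.** By [HLS, Appendix], a subsequence converges to some $(S^3,d_\infty)$ uniformly, in the Gromov–Hausdorff sense, and in the intrinsic flat sense. We have $d_\infty\le d_{\rm round}$, with strict inequality along $\gamma$, whose length is always $2\pi/e$. A surjective $1$-Lipschitz self-map of a compact metric space is an isometry. Hence $(S^3,d_\infty)$ is not the unit sphere. This disproves the conjecture.

**The exponent $q=2$ fails.** After scaling by factors tending to one, the $g_i$ satisfy the hypotheses of Theorem B, and hence of Theorem A, with $\varepsilon_i\to0$. If $q=2$ were allowed, taking $\eta=\varepsilon_i^{1/4}$ would give balls with $\sum r_j\to0$.

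Merge them into balls with disjoint closures without increasing $\sum r_j$. Each boundary sphere separates $(S^3,g_i)$. So the excursions of a geodesic outside the image of $\Phi$ can be replaced by paths on these spheres, of total length $O(\sum r_j)$. Thus $\Phi$ distorts distances by $o(1)$. Its image has almost full volume, so it is asymptotically dense. The limit would then be the unit sphere, a contradiction. ∎
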